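\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\ind}{ind}

\title{The column number of $\Delta$-modular matrices is $m^2+\Theta(m\Delta)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integer matrix with $m$ rows and rank $m$, whose $m\times m$ minors are at most $\Delta$ in absolute value, has at most $m^2+m+1+32m(\Delta-1)$ distinct columns. This holds for all $m$ and $\Delta$. The standard lower bound is the same expression with $2$ in place of $32$. The best previous bounds were $O(m^2\Delta)$ in general, and $m^2+O(m\Delta^7)$ for $m$ large in terms of $\Delta$.
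\end{abstract}

\maketitle

\section{Introduction}

An integer matrix with $m$ rows and rank $m$ is \emph{$\Delta$-modular} if the largest absolute value of its $m\times m$ minors is $\Delta$. The \emph{generalized Heller constant} $\h(\Delta,m)$ is the maximum number of pairwise distinct columns of such a matrix. Heller~\cite{Heller} proved that $\h(1,m)=m^2+m+1$. The difference set of $\{0,e_1,\dots,e_m,2e_1,\dots,\Delta e_1\}$ shows that
\begin{equation}\label{eq:lower}
\h(\Delta,m)\ \ge\ m^2+m+1+2m(\Delta-1).
\end{equation}
Lee, Paat, Stallknecht and Xu~\cite{LPSX} proved that equality holds if $\Delta\le2$ or $m\le2$, and conjectured that it always holds. Paat, Walsh and Xu~\cite{PWX} confirmed this for $\Delta=3$ and large $m$. Averkov and Schymura~\cite{AS} found counterexamples for $\Delta\in\{4,8,16\}$. They noted that these leave open the qualitative form of the conjecture,
\begin{equation}\label{eq:conj}
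\h(\Delta,m)=\Theta(m^2+m\Delta),
\end{equation}
which is restated as a conjecture in~\cite{PGTM}.

\subsection*{Previous upper bounds}
The main theorem of~\cite{AS} is $\h(\Delta,m)=O(m^4\Delta)$, with $O(m^3\Delta)$ for odd $\Delta$. The best general bounds obtained since then are the following.
\begin{itemize}
\item Pribytkova, Gribanov, Taletskii and Moiseev~\cite{PGTM} proved $\h(\Delta,m)\le\Delta(m^2+m)+1$ for all $m$ above an absolute threshold.
\item Kroeker and Lund~\cite{KL} proved $\h(\Delta,m)\le(2\Delta-1)(m^2+m)+1$ for all $m$.
\item Paat, Stallknecht, Walsh and Xu~\cite{PSWX}, refining work of Geelen, Nelson and Walsh~\cite{GNW}, bounded the number of non-parallel columns when $m$ is sufficiently large in terms of $\Delta$. With a transfer lemma from~\cite{KL}, this gives $\h(\Delta,m)\le m^2+m+1+160\Delta^7m+6(\Delta-1)$ in that range.
\end{itemize}
For $\Delta=m$, these results place $\h(\Delta,m)$ only between the orders $m^2$ and $m^3$.

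\subsection*{New results}

\begin{theorem}\label{thm:main}
For all positive integers $m$ and $\Delta$,
\[
\h(\Delta,m)\ \le\ m^2+m+1+32\,m(\Delta-1).
\]
\end{theorem}

Together with \eqref{eq:lower}, this proves the conjecture \eqref{eq:conj} in the stronger form
\[
m\Delta\ \le\ \h(\Delta,m)-m^2\ \le\ 32\,m\Delta\qquad\text{for all $m,\Delta\ge1$.}
\]
We do not claim that the constant $32$ is optimal. The bound $\h(4,m)\ge m^2+9m-3$ of~\cite{AS} shows that it cannot be replaced in Theorem~\ref{thm:main} by anything below $8/3$.

The main step is a bound on the number of points lost in one projection. For a finite spanning set $X\subset\Z^m$, let $\Delta(X)$ be the largest absolute value of the determinant of $m$ vectors of $X$. For a rational subspace $F$, let $X/F$ be the image of $X$ in the lattice $\Z^m/(\Z^m\cap F)\cong\Z^{m-\dim F}$.

\begin{theorem}\label{thm:proj}
Let $X\subset\Z^m$ be a finite set spanning $\R^m$, and let $L$ be any rational line through the origin. Then
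\[
|X|-|X/L|\ \le\ \bigl(\pi(m-1)+2\bigr)\Delta(X).
\]
If $\Delta(X/L)=1$, then $|X|-|X/L|\le 2m\,\Delta(X)$.
\end{theorem}

This also gives a better constant for large $\Delta$, and the exact bound in a special case.

\begin{corollary}\label{cor}
\textup{(a)} For all $m$ and $\Delta$ we have $\h(\Delta,m)\le(\pi(m-1)+2)\Delta+33m^2\Delta^{1-1/m}$. Thus, for fixed $m$ and $\Delta\to\infty$, the bound \eqref{eq:lower} is tight up to a factor less than $\pi/2$.

\textup{(b)} If $X\subset\Z^m$ is a finite spanning set and $\Delta(X/L)=1$ for some rational line $L$, then $|X|\le m^2+m+1+2m(\Delta(X)-1)$. This is sharp.
\end{corollary}

\subsection*{Method and credits}
Theorem~\ref{thm:proj} follows from an inequality for the total length of the lattice chords of a symmetric convex body, proved in Section~\ref{sec:chord}. It can be seen as a lattice analogue of the Bondy--Fan theorem on heavy cycles in weighted graphs~\cite{BF}. The planar case is Sas's averaging argument~\cite{Sas}. The induction step uses the radial isotropic position of Barthe~\cite{Barthe} and Forster~\cite{Forster}.

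Comparing local and global second moments in that position is a technique of Dvir--Saraf--Wigderson and de Borbon--Panov; see the account in~\cite[\S1.3]{KL}. Induction by contracting a point that causes little loss is used in~\cite{DEPRS,KL}. In~\cite{KL}, a contraction in rank $r$ loses a fraction at most $2/r$ of the points, which leads to a quadratic bound. We instead weight points by chord lengths and project along the two endpoints of a chord. This loses a fraction at most $1/r$ of the weight, which leads to a linear bound.

If at most five independent vectors of $X$ generate a non-primitive sublattice, then projecting them out divides $\Delta$ by at least two. The same effect underlies the use of stacks in~\cite{GNW,PSWX}. By Theorem~\ref{thm:proj}, this costs only $O(m\Delta)$ points. If there are no such vectors, an exact count modulo $2$, given in Section~\ref{sec:local}, finds a projection that loses few points. The proof of Theorem~\ref{thm:main} is self-contained.

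\section{Notation}

For a nonempty compact set $K\subset\R^n$ put
\[
\Delta(K)=\max\{|\det(v_1,\dots,v_n)|:v_1,\dots,v_n\in K\},
\]
with $\Delta(K)=1$ if $n=0$. By multilinearity, $\Delta(\conv(K\cup-K))=\Delta(K)$. Suppose the coordinates are split as $\R^n=\R^k\times\R^{n-k}$, that $K$ meets the first factor, and that $\mathrm{pr}$ is the projection onto the second factor. Block triangular determinants give
\begin{equation}\label{eq:block}
\Delta(K\cap\R^k)\cdot\Delta(\mathrm{pr}\,K)\le\Delta(K),
\end{equation}
where the factors on the left are computed in $\R^k$ and $\R^{n-k}$.

The \emph{index} $\ind(I)$ of a linearly independent set $I\subset\Z^m$ is the index of the group generated by $I$ in $\Z^m\cap\lin I$. Every rational subspace can be moved to a coordinate subspace by an element of $\mathrm{GL}_m(\Z)$. Hence \eqref{eq:block} shows that, for every independent subset $I$ of a finite spanning set $X\subset\Z^m$,
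\begin{equation}\label{eq:index}
\ind(I)\cdot\Delta(X/\lin I)\le\Delta(X).
\end{equation}

\section{The chord inequality}\label{sec:chord}

Let $r\ge1$. Call $K\subset\R^r\times\R$ \emph{admissible} if it is compact and convex, $K=-K$, and its projection $\overline K$ to $\R^r$ contains $r$ linearly independent integer points. In particular, $\Delta(\overline K)\ge1$. For $y\in\overline K$ write
\[
\{\tau:(y,\tau)\in K\}=[\tau^-(y),\tau^+(y)],\qquad \ell_K(y)=\tau^+(y)-\tau^-(y).
\]
The function $\ell_K$ is nonnegative, even and concave on $\overline K$. Define
\[
S(K)=\sum_{y\in\overline K\cap\Z^r,\ y\ne0}\ell_K(y).
\]

\begin{theorem}\label{thm:chord}
Every admissible $K\subset\R^r\times\R$ satisfies $S(K)\le\pi r\,\Delta(K)$. If $\Delta(\overline K)=1$, then $S(K)\le 2r\,\Delta(K)$.
\end{theorem}

We need two lemmas. The first is the radial isotropy theorem~\cite{Barthe,Forster}, whose short proof we include.

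\begin{lemma}\label{lem:iso}
Let $V\subset\R^r\setminus\{0\}$ be finite, with weights $w(y)\ge0$ of total $S>0$. Suppose that $w(V\cap U)<S\dim(U)/r$ for every subspace $U$ with $0<\dim U<r$. Then there is an inner product on $\R^r$ for which
\[
\sum_{y\in V}w(y)\cos^2\angle(x,y)=\frac Sr\qquad\text{for all }x\ne0.
\]
\end{lemma}

\begin{proof}
We first show that $\Phi(T)=\sum_y w(y)\log|Ty|$ attains its infimum on $\mathrm{SL}_r(\R)$. Suppose that a minimizing sequence $T_n$ is unbounded. Let $\sigma_1\ge\dots\ge\sigma_r$ be the singular values of $T_n$. After passing to a subsequence, $\sigma_1/\sigma_r\to\infty$ and the corresponding right singular vectors converge to an orthonormal basis $b_1,\dots,b_r$.

Let $w_j$ be the total weight of those $y$ for which $j$ is the first index with $\langle y,b_j\rangle\neq0$. For such $y$ we have $\log|T_ny|\ge\log\sigma_j-O(1)$. Since $\sum_j\log\sigma_j=0$, summation by parts gives
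\[
\Phi(T_n)\ \ge\ \sum_{k=1}^{r-1}\Bigl(w_1+\dots+w_k-\frac{kS}r\Bigr)\log\frac{\sigma_k}{\sigma_{k+1}}-O(1).
\]
Each coefficient is positive, by the hypothesis for $U=\lin(b_{k+1},\dots,b_r)$. So $\Phi(T_n)\to\infty$, a contradiction.

Let $T$ be a minimizer and put $u_y=Ty/|Ty|$. Differentiating $\Phi(e^{sH}T)$ at $s=0$ gives $\sum_yw(y)\langle Hu_y,u_y\rangle=0$ for every matrix $H$ of trace zero. So $\sum_yw(y)u_yu_y^{\top}$ is a scalar matrix, and its trace is $S$. The inner product $\langle T\cdot,T\cdot\rangle$ is therefore as required.
\end{proof}

Write $\cos_+\theta=\max\{0,\cos\theta\}$.

\begin{lemma}\label{lem:tri}
If $\alpha,\beta,\gamma$ are the angles of a triangle and $a,b,c$ are any nonnegative reals, then
\[
2(ab+bc+ca)-a^2-b^2-c^2\ \le\ 4\bigl(bc\cos_+^2\alpha+ca\cos_+^2\beta+ab\cos_+^2\gamma\bigr).
\]
\end{lemma}

\begin{proof}
If an angle is obtuse, say $\gamma$, replace $(\beta,\gamma)$ by $(\beta+\gamma-\frac\pi2,\frac\pi2)$. This does not increase the right side. So we may assume that no angle is obtuse. Then the right side minus the left side equals
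\[
a^2+b^2+c^2+2bc\cos2\alpha+2ca\cos2\beta+2ab\cos2\gamma=\bigl|a+be^{2i\gamma}+ce^{-2i\beta}\bigr|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chord}]
Put $\kappa=2$ if $\Delta(\overline K)=1$, and $\kappa=\pi$ otherwise. Write
\[
\ell=\ell_K,\qquad S=S(K),\qquad Y=\overline K\cap\Z^r,\qquad Y^*=Y\setminus\{0\}.
\]
We prove $S\le\kappa r\Delta(K)$ by induction on $r$. We may assume that $S>0$.

\smallskip\noindent\emph{Step 1: the case $r=1$.}
Let $\overline K=[-a,a]$ and $p,q\in[0,a]$. As $(p,\tau)$ and $(q,\tau')$ range over the chords above $p$ and $q$, their determinant $p\tau'-q\tau$ ranges over an interval of length $p\ell(q)+q\ell(p)$. Hence
\begin{equation}\label{eq:planar}
p\,\ell(q)+q\,\ell(p)\le2\Delta(K).
\end{equation}
Put $p=a\cos\theta$ and $q=a\sin\theta$, and integrate over $\theta\in[0,\pi/2]$. This gives $2\int_0^a\ell\le\pi\Delta(K)$. Since $\ell$ is even and concave, it is nonincreasing on $[0,a]$. So $S\le2\int_0^a\ell\le\pi\Delta(K)$. If $\Delta(\overline K)=1$, then $a=1$, and \eqref{eq:planar} gives $S=2\ell(1)\le2\Delta(K)$.

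From now on, $r\ge2$.

\smallskip\noindent\emph{Step 2: heavy subspaces.}
Suppose that a subspace $U$ of dimension $k$, with $0<k<r$, satisfies $\sum_{y\in Y^*\cap U}\ell(y)\ge kS/r$. Replacing $U$ by $\lin(Y^*\cap U)$ preserves this property, so assume that $U$ is spanned by points of $Y$. After a change of coordinates in $\mathrm{GL}_r(\Z)$, we have $U=\R^k\times\{0\}$.

The section $K_U=K\cap(U\times\R)$ is admissible in $\R^k\times\R$. The projection of $Y$ to the other $r-k$ coordinates is a spanning set of integer points. So \eqref{eq:block} gives $\Delta(K_U)\le\Delta(K)$ and $\Delta(\overline{K_U})\le\Delta(\overline K)$. By induction,
\[
kS/r\le S(K_U)\le\kappa k\Delta(K),
\]
and we are done. We may therefore assume that there is no such $U$. By Lemma~\ref{lem:iso}, we can fix an inner product on $\R^r$ with
\begin{equation}\label{eq:iso}
\sum_{x,y\in Y^*}\ell(x)\ell(y)\cos^2\angle(x,y)=\frac{S^2}r.
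\end{equation}

\smallskip\noindent\emph{Step 3: projecting along the endpoints of a chord.}
For $x\in Y^*$ define
\[
\lambda(x)=\sum_{y\in Y^*\cap\R x}\ell(y)\ +\ \frac12\sum_{\substack{y\in Y\setminus\R x\\ y+x\in Y}}\bigl(\ell(y)+\ell(y+x)-\ell(x)\bigr).
\]
We claim that
\begin{equation}\label{eq:retain}
S-\lambda(x)\le\kappa(r-1)\Delta(K)\qquad\text{for every }x\in Y^*.
\end{equation}
Choose integer coordinates in which $x=se_r$ with $s$ a positive integer. Write $y=(y',y_r)$ with $y'\in\R^{r-1}$. For each choice of sign, let $K^\pm\subset\R^{r-1}\times\R$ be the image of $K$ under the linear map
\[
(y,\tau)\longmapsto\Bigl(y',\ \tau-\frac{y_r}s\,\tau^\pm(x)\Bigr).
\]
Both sets are admissible. The map is a shear of determinant $1$, which takes the point $(x,\tau^\pm(x))\in K$ to $(se_r,0)$, followed by deletion of the coordinate $y_r$. So \eqref{eq:block} gives $s\Delta(K^\pm)\le\Delta(K)$. Likewise $s\Delta(\overline{K^\pm})\le\Delta(\overline K)$. By induction,
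\begin{equation}\label{eq:ind}
s\,S(K^\pm)\le\kappa(r-1)\Delta(K).
\end{equation}

Partition $Y\setminus\R x$ into \emph{strings}, that is, its nonempty intersections with the cosets of $\Z x$. By convexity, each string has the form $\{y,y+x,\dots,y+jx\}$ with $j\ge0$. It lies over a single nonzero point $y'\in\Z^{r-1}$, and at most $s$ strings lie over the same $y'$. Comparing the images of the endpoints of the chords above $y$ and $y+jx$, we get
\begin{align*}
\ell_{K^+}(y')&\ge\tau^+(y)-\tau^-(y+jx)+j\tau^+(x),\\
\ell_{K^-}(y')&\ge\tau^+(y+jx)-\tau^-(y)-j\tau^-(x).
\end{align*}
Averaging these inequalities gives
\begin{align*}
\frac{\ell_{K^+}(y')+\ell_{K^-}(y')}2
&\ge\frac{\ell(y)+\ell(y+jx)+j\ell(x)}2\\
&=\sum_{i=0}^j\ell(y+ix)-\frac12\sum_{i=0}^{j-1}\bigl(\ell(y+ix)+\ell(y+(i+1)x)-\ell(x)\bigr).
\end{align*}
The sum of the last expression over all strings is $S-\lambda(x)$. The sum of the left side over all strings is at most $\frac s2(S(K^+)+S(K^-))$. Now \eqref{eq:ind} gives \eqref{eq:retain}.

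\smallskip\noindent\emph{Step 4: the average loss.}
A \emph{triangle} is a set $\{x,y,z\}\subset Y^*$ of three pairwise linearly independent vectors with $x+y+z=0$. In the second sum defining $\lambda(x)$, put $z=-(x+y)$. Each triangle containing $x$ then appears exactly twice, and $\ell(z)=\ell(y+x)$. Therefore
\begin{equation}\label{eq:avg}
\sum_{x\in Y^*}\ell(x)\lambda(x)=\sum_{\substack{x,y\in Y^*\\ \text{parallel}}}\ell(x)\ell(y)+\sum_{\text{triangles }\{x,y,z\}}Q\bigl(\ell(x),\ell(y),\ell(z)\bigr),
\end{equation}
where the first sum on the right is over ordered pairs, including $y=x$, and
\[
Q(a,b,c)=a(b+c-a)+b(c+a-b)+c(a+b-c).
\]
This is the left side of the inequality in Lemma~\ref{lem:tri}.

For independent $x,y$ put $q(x,y)=\cos_+^2\angle(x,-y)$. Then $q$ is symmetric and
\[
q(x,y)+q(x,-y)=\cos^2\angle(x,y).
\]
The vectors of a triangle $\{x,y,z\}$ are the sides of a Euclidean triangle, in which the angle between the sides $x$ and $y$ is $\angle(x,-y)$. By Lemma~\ref{lem:tri},
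\[
Q\bigl(\ell(x),\ell(y),\ell(z)\bigr)\le4\bigl(\ell(x)\ell(y)q(x,y)+\ell(y)\ell(z)q(y,z)+\ell(z)\ell(x)q(z,x)\bigr).
\]
An unordered pair $\{x,y\}$ lies in at most one triangle. Hence the sum over triangles in \eqref{eq:avg} is at most
\[
2\sum\ell(x)\ell(y)q(x,y)=\sum\ell(x)\ell(y)\cos^2\angle(x,y).
\]
Here both sums run over ordered independent pairs in $Y^*$, and the equality uses the symmetry $y\mapsto-y$. Parallel pairs have $\cos^2\angle(x,y)=1$, so \eqref{eq:avg} and \eqref{eq:iso} yield
\[
\sum_{x\in Y^*}\ell(x)\lambda(x)\le\frac{S^2}r.
\]
Thus $\lambda(x)\le S/r$ for some $x\in Y^*$. For this $x$, inequality \eqref{eq:retain} gives $\frac{r-1}rS\le\kappa(r-1)\Delta(K)$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
For $m=1$ the claim is $|X|-1\le2\Delta(X)$, which is clear. Let $m\ge2$, and choose integer coordinates in which $L=\R e_m$. The set $K=\conv(X\cup-X)$ is admissible with $r=m-1$. It satisfies $\Delta(K)=\Delta(X)$ and $\Delta(\overline K)=\Delta(X/L)$.

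At most $\ell_K(y)+1$ points of $X$ lie over a point $y\in X/L$. Hence
\[
|X|-|X/L|\le S(K)+\ell_K(0).
\]
By \eqref{eq:block} we have $\frac12\ell_K(0)\,\Delta(\overline K)\le\Delta(K)$, so $\ell_K(0)\le2\Delta(K)$. Both claims now follow from Theorem~\ref{thm:chord}.
\end{proof}

\section{Locally unimodular sets}\label{sec:local}

Call a finite set $X\subset\Z^m$ with $0\in X=-X$ \emph{locally unimodular} if every linearly independent subset of $X$ with at most five elements has index $1$. No condition is placed on larger subsets.

\begin{proposition}\label{prop:local}
Let $X$ be locally unimodular with $|X|=2p+1\ge3$. Then there are a rational line $L$ and an integer $t\ge0$ such that
\[
|X|-|X/L|\le2t+2\qquad\text{and}\qquad\binom{t+2}2\le p.
\]
\end{proposition}

Step 2 of the proof is a local form of the classical fact that the Fano plane is not representable over $\R$.

\begin{proof}
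By the \emph{residue} of an integer vector we mean its class in $\F_2^m$. We use three facts.
\begin{enumerate}
\item[(U1)] Given at most five vectors of $X$, they are independent over $\R$ if and only if their residues are independent over $\F_2$.
\item[(U2)] If $T\subset X$ and $|T|\le5$, then every integer vector in $\lin T$ is an integer combination of $T$.
\item[(U3)] If $k\le5$ and the residues of $x_1,\dots,x_k\in X\setminus\{0\}$ are minimally dependent, then $\pm x_1\pm\dots\pm x_k=0$ for some choice of signs.
\end{enumerate}
For (U1), an odd minor is nonzero, and conversely a set of index $1$ extends to a basis of $\Z^m$. For (U2), choose a basis of $\lin T$ inside $T$. For (U3), fact (U1) shows that the vectors satisfy a linear relation that is unique up to scaling and has no zero coefficient. By (U2), the ratio of any two coefficients is an integer, and hence is $\pm1$.

The nonzero vectors of $X$ are primitive. By (U1), they have nonzero residues, and two of them have the same residue only if they agree up to sign. So their residues form a set $E\subset\F_2^m\setminus\{0\}$ with $|E|=p$. Each $e\in E$ has a lift $\hat e\in X$, unique up to sign. For nonzero $v\in\F_2^m$, a \emph{$v$-pair} is a two-element subset of $E$ with sum $v$. Let $t(v)$ be the number of $v$-pairs. Distinct $v$-pairs are disjoint, and
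\begin{equation}\label{eq:pairs}
\sum_{v\ne0}t(v)=\binom p2.
\end{equation}

\smallskip\noindent\emph{Step 1: for every $x\in E$,}
\begin{equation}\label{eq:loss}
|X|-|X/\R\hat x|\le2t(x)+2.
\end{equation}
The fibre of $X$ over zero is $\{0,\pm\hat x\}$, which accounts for a loss of $2$. If $y$ and $y+j\hat x$ are distinct points of another fibre, then they are independent and $\hat x$ lies in their span. So $j=\pm1$ by (U2). Thus every other fibre has at most two points.

The residues of a two-point fibre form an $x$-pair $\{a,b\}$. At most one of $\hat a+\hat b$ and $\hat a-\hat b$ lies in $\{\pm\hat x\}$. So each $x$-pair arises from at most two fibres, which are negatives of each other. This proves \eqref{eq:loss}.

\smallskip\noindent\emph{Step 2: diamonds.}
A \emph{diamond} is an unordered pair of distinct $x$-pairs $\{a,b\},\{c,d\}$, where $x\in E$. Its two \emph{diagonals} are
\[
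v=a+c=b+d\qquad\text{and}\qquad w=a+d=b+c.
\]
Call a nonzero $u\in\F_2^m$ \emph{poor} if $u\notin E$ and $t(u)\le3$. We show that \emph{every diamond has a poor diagonal}.

Fix a diamond as above, and write $\langle\cdot\rangle$ for the span over $\F_2$. The elements $x,a,c$ are independent. Put
\[
H=\{0,x,v,w\},\qquad P=\langle x,a,c\rangle=H\cup\{a,b,c,d\}.
\]
Here $H$ is a subspace and $a\notin H$. By (U3), we can choose the lifts so that
\[
\hat x=\hat a+\hat b=\hat c+\hat d.
\]
A \emph{witness} for $v$ is either a $v$-pair disjoint from $P$ or, if $v\in E$, the set $\{v\}$. Witnesses for $w$ are defined in the same way.

Let $T$ be a witness for $v$. We claim that $\hat a-\hat c$ lies in the real span of the lifts of $T$. Both $T\cup\{a,c\}$ and $T\cup\{b,d\}$ consist of three or four distinct nonzero elements with sum zero, so both are minimally dependent. By (U3), there are signed sums $z,z'$ of the lifts of $T$ with
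\[
z=\pm\hat a\pm\hat c\qquad\text{and}\qquad z'=\pm\hat b\pm\hat d.
\]
We have $z'=\pm z$. This is clear if $|T|=1$. If $|T|=2$ and $z'\ne\pm z$, then the lifts of $T$ lie in $\lin(z,z')\subset\lin(\hat x,\hat a,\hat c)$, which contradicts (U1) because $T\cap P=\emptyset$. So the coefficient of $\hat x$ in $z'$, with respect to the basis $\hat x,\hat a,\hat c$, is zero. Since $\hat b=\hat x-\hat a$ and $\hat d=\hat x-\hat c$, this forces $z'=\pm(\hat a-\hat c)$, proving the claim.

In the same way, $\hat a-\hat d$ lies in the real span of the lifts of any witness $T'$ for $w$. Now
\[
2\hat a=\hat x+(\hat a-\hat c)+(\hat a-\hat d),
\]
and the set $\{x\}\cup T\cup T'$ has at most five elements. By (U2), $\hat a$ is an integer combination of their lifts. Reducing modulo $2$, we obtain
\begin{equation}\label{eq:witness}
a\in\langle\{x\}\cup T\cup T'\rangle\qquad\text{for all witnesses $T$ for $v$ and $T'$ for $w$.}
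\end{equation}
On the other hand,
\begin{equation}\label{eq:notin}
a\notin H+\langle u\rangle\qquad\text{for every }u\notin P,
\end{equation}
because this subspace meets $P$ exactly in $H$.

Suppose that neither $v$ nor $w$ is poor. Every $v$-pair is contained in $P$ or disjoint from it, and at most three are contained in $P$. So $v$ has a witness, and likewise so does $w$. If $v\in E$, take $T=\{v\}$. The span in \eqref{eq:witness} is then $H$, or $H+\langle u\rangle$ with $u\notin P$, and neither contains $a$. Hence $v\notin E$, and by symmetry $w\notin E$.

It follows that $t(v)\ge4$, and that the only $v$-pairs in $P$ are $\{a,c\}$ and $\{b,d\}$. So $v$ has two distinct witnesses $\{u_1,u_1+v\}$ and $\{u_2,u_2+v\}$. Let $\{u,u+w\}$ be a witness for $w$. By \eqref{eq:witness} we have $a\in H+\langle u_i,u\rangle$ for $i=1,2$. By \eqref{eq:notin}, this forces $a\in u_i+u+H$. Thus $u_1+H=u_2+H$.

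The two witnesses for $v$ therefore fill this four-element coset, so the coset is contained in $E\setminus P$. In particular, $\{u_1,u_1+w\}$ is a witness for $w$. Applying \eqref{eq:witness} to $T=\{u_1,u_1+v\}$ and $T'=\{u_1,u_1+w\}$ gives $a\in H+\langle u_1\rangle$. This contradicts \eqref{eq:notin}, so every diamond has a poor diagonal.

\smallskip\noindent\emph{Step 3: counting.}
The number of diamonds is $\sum_{x\in E}\binom{t(x)}2$. The four elements of a diamond with diagonal $v$ form two $v$-pairs, and four such elements can be split into pairs in only two other ways. So a poor $v$ is a diagonal of at most $2\binom{t(v)}2\le2t(v)$ diamonds. By Step 2 and \eqref{eq:pairs},
\[
\sum_{x\in E}\binom{t(x)}2\ \le\ 2\sum_{v\notin E\cup\{0\}}t(v)\ =\ p(p-1)-2\sum_{x\in E}t(x).
\]
Since $\binom t2+2t+1=\binom{t+2}2$, this says that $\sum_{x\in E}\binom{t(x)+2}2\le p^2$. So some $x\in E$ has $\binom{t(x)+2}2\le p$. By \eqref{eq:loss}, the line $L=\R\hat x$ and the integer $t=t(x)$ are as required.
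\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f(m,\Delta)=m^2+m+1+32m(\Delta-1)$. We show by induction on $m\ge0$ that, for every integer $\Delta\ge1$, every finite spanning set $X\subset\Z^m$ with $\Delta(X)\le\Delta$ satisfies $|X|\le f(m,\Delta)$. This is trivial for $m=0$.

Let $m\ge1$ and suppose that $|X|>f(m,\Delta)$. Adding $0$ and $-X$ to $X$ does not change $\Delta(X)$, so assume that $0\in X=-X$. Then $|X|$ and $f(m,\Delta)$ are both odd. Since $f(m,\Delta)\ge 2m+1$, we can delete pairs $\pm x$, while keeping a fixed basis of $\R^m$, until
\[
|X|=f(m,\Delta)+2.
\]

\smallskip\noindent\emph{Case 1: $X$ is not locally unimodular.}
There is an independent set $\{x_1,\dots,x_k\}\subset X$ with $1\le k\le5$ and index at least $2$. Put $X_j=X/\lin(x_1,\dots,x_j)$ for $0\le j\le k$. By \eqref{eq:index}, we have $\Delta(X_j)\le\Delta$ for all $j$, and $1\le\Delta(X_k)\le\Delta/2$.

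Each $X_{j+1}$ is the projection of $X_j$ along a rational line. So Theorem~\ref{thm:proj} gives $|X_j|-|X_{j+1}|\le\pi m\Delta$. By induction, and since $5\pi<16$,
\begin{align*}
|X|&\le f\bigl(m-k,\Delta(X_k)\bigr)+5\pi m\Delta\\
&\le m^2+m+1+32m\Bigl(\frac\Delta2-1\Bigr)+16m\Delta\ =\ f(m,\Delta).
\end{align*}
This is a contradiction.

\smallskip\noindent\emph{Case 2: $X$ is locally unimodular.}
Put $A=16(\Delta-1)$. Then $|X|=2p+1$ with
\[
p=\binom{m+1}2+mA+1.
\]
Take $L$ and $t$ from Proposition~\ref{prop:local}. The line $L$ constructed there is spanned by a vector of $X$, so $\Delta(X/L)\le\Delta$ by \eqref{eq:index}. By induction,
\[
2t+2\ \ge\ |X|-|X/L|\ \ge\ f(m,\Delta)+2-f(m-1,\Delta)\ =\ 2m+2A+2.
\]
So $t\ge m+A$, and therefore
\[
p\ \ge\ \binom{m+A+2}2\ \ge\ \binom{m+2}2+mA\ =\ p+m.
\]
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
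(a) Let $X\subset\Z^m$ have $\Delta(X)=\Delta$, and put $K=\conv(X\cup-X)$ and $\rho=(\Delta/m!)^{1/m}$. The body $K$ contains a cross-polytope of volume $2^m\Delta/m!$, so $\rho^{-1}K$ has volume at least $2^m$. By Minkowski's theorem, $\rho z\in K$ for some primitive vector $z\in\Z^m$.

Let $L=\R z$. By \eqref{eq:block}, we have $\Delta(X/L)\le\Delta/\rho\le m\Delta^{1-1/m}$. Theorem~\ref{thm:main} then gives
\[
|X/L|\le f\bigl(m-1,\Delta(X/L)\bigr)\le m^2+32m^2\Delta^{1-1/m}\le33m^2\Delta^{1-1/m}.
\]
Adding the bound of Theorem~\ref{thm:proj} proves (a).

(b) We have $|X/L|\le f(m-1,1)=m^2-m+1$. By the second part of Theorem~\ref{thm:proj},
\[
|X|\le m^2-m+1+2m\Delta(X)=m^2+m+1+2m(\Delta(X)-1).
\]
The set that gives \eqref{eq:lower} attains this bound, with $L=\R e_1$.
\end{proof}

\end{document}
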